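\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Merge Trees and the Number of Modes of Isotropic Gaussian Mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A mixture of $k$ Gaussians with a common covariance matrix can have more than $k$ modes, and it is a long-standing problem to determine how many. The best lower bound known to us is about $k^{1.26}$. We show that no polynomial upper bound exists: there are equally weighted mixtures with at least $2^{\sqrt{k/8}}$ nondegenerate modes. We also show that the number of modes is superlinear in every fixed dimension $d\ge 8$, with an exponent that tends to $2$ as $d$ grows. The constructions count leaves of the merge tree of the density, which survive when the mixing measure is replaced by a much sparser one. In the opposite direction, viewing modes as barycenters gives a bound on the number of prominent modes above a given height that depends on neither $k$ nor $d$. The same viewpoint gives an algorithm that approximates the maximum of the density within a factor $1-\varepsilon$ in time $d\cdot k^{O(\log\log k+\log(1/\varepsilon))}$.
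\end{abstract}

\medskip
{\em Keywords:} Gaussian mixture, modes, kernel density estimator, merge trees, limited independence.

\medskip
{\em 2020 Mathematics Subject Classification:} 62H30, 62G07, 62R40, 68W25

\section{Introduction}

This paper studies the number of local maxima of a Gaussian mixture whose components all have the same shape. Its main goal is to show that this number is not bounded by any polynomial in the number of components. We describe modes in the language of merge trees, following the treatment of barycenters and modes by Mio and Needham \cite{MN}.

\subsection{Modes of Gaussian Mixtures}

For a Borel probability measure $\mu$ on $\R^d$, let
\begin{equation}\label{E:f}
f_\mu(x)\coloneqq\int e^{-|x-a|^2/2}\,d\mu(a).
\end{equation}
If $\mu$ has $k$ atoms, we call $f_\mu$ a \emph{$k$-mixture} and the atoms its \emph{centers}. After a linear change of variables and a normalization, every Gaussian mixture with a common covariance matrix has this form. This includes every Gaussian kernel density estimator with a fixed bandwidth. A \emph{mode} is a local maximum of $f_\mu$, and it is \emph{nondegenerate} if the Hessian there is invertible. Let $M(d,k)$ be the largest number of nondegenerate modes of a $k$-mixture on $\R^d$, and let $M(k)\coloneqq\max_d M(d,k)$. Modes are the clusters sought by the mean shift algorithm \cite{FH}, so $M(k)$ measures how many clusters Gaussian smoothing can create out of $k$ data points.

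On the line there are at most $k$ modes \cite{Sil}. Carreira-Perpi\~n\'an and Williams conjectured the same bound in all dimensions \cite{CW1}, but an example of Duistermaat with three centers in the plane has four modes \cite{CW2}. Edelsbrunner, Fasy and Rote \cite{EFR} showed that centers at the vertices of a regular simplex can give exponentially many critical points, but only one extra mode. Using products of triangles, they obtained $k^{\log_3 4}\approx k^{1.26}$ modes, in a dimension that grows with $k$. Am\'endola, Engstr\"om and Haase \cite{AEH} proved that a mixture of $k$ Gaussians on $\R^d$ has at most $2^{d+\binom k2}(5+3d)^k$ nondegenerate critical points. For $k$-mixtures one can pass to the affine span of the centers, so $M(k)\le 2^{O(k^2)}$. They also constructed mixtures with $\binom kd+k$ modes, but these use elongated components with different covariance matrices.

As far as we know, these results have left two basic questions open. Is $M(k)$ bounded by a polynomial in $k$? Is $M(d,k)=O(k)$ for each fixed $d$? We answer both in the negative. Theorems \ref{T:main} and \ref{T:fixed} show that
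\begin{equation}\label{E:results}
M(k)\ge 2^{\sqrt{k/8}}\quad(k\ge8),\qquad\qquad
M(4t-4,k)\ge c_t\,k^{2-2/t}\quad(t\ge3,\ k\text{ large}),
\end{equation}
where $c_t>0$. Both bounds hold with equal weights, so they apply to kernel density estimators.

\begin{example}[Many Modes from Few Centers]
Theorem \ref{T:main} gives a set of $2048$ points in $\R^{32}$ whose Gaussian kernel density estimator has at least $2^{32}$ modes, which is more than four billion. For comparison, $2048^{\log_34}$ is about $15{,}000$.
\hfill$\Diamond$
\end{example}

\subsection{Merge Trees}

Mio and Needham \cite{MN} regard modes as barycenters, namely as local minima of the Fr\'echet variance for a diffusion distance. For the heat kernel on $\R^d$ at the appropriate scale, this variance is a decreasing affine function of $f_\mu$. Individual minima are unstable, so they study the merge tree of the sublevel sets, whose leaves are the modes. Their Coupling Lemma shows that two measures with uniformly close deviation functions have close trees. Related stability results for functions appear in \cite{MBW,CGOS}.

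Our constructions involve an elementary stability property of a similar kind. The uniform measure on the vertices of a cube of suitable size has a merge tree with $2^d$ leaves, but it also has $2^d$ atoms. We replace it by a measure on only $2d^2$ vertices. When the cube is close to the size at which its modes coalesce, they all lie in a box of side $O(h)$ for a small parameter $h$, and their branches have length of order $h^4$. If the two measures have the same moments up to order five, then the logarithms of their densities differ by $O(h^6)$ on this box. Hence every leaf survives. Moment matching is a standard tool for approximating mixtures \cite{GV}, and the sparse measure is the classical sample space of Alon, Babai and Itai \cite{ABI}. The new point is that, near the bifurcation, a fixed number of moments preserves exponentially many leaves.

\subsection{Prominent Modes}

The modes just described occur where the density is very small. Theorem \ref{T:upper} shows that this is unavoidable. For any probability measure in any dimension, at most $(20H/\delta)^{4H}$ modes have height at least $e^{-H}$ and are separated by branches of length $\delta$ in the merge tree of $-\log f_\mu$. It follows that the heights in our example are optimal up to a logarithmic factor in the exponent.

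The estimates behind this bound also apply to finding the highest mode. The algorithms of Lee, Li and Musco \cite{LLM} and of Luo, Musco and Widdershoven \cite{LMW} find a point where $f_\mu$ is within a factor $1-\varepsilon$ of its maximum. Their running times in high dimensions are exponential in a polynomial of $\log k$ and $1/\varepsilon$. The latter paper proves NP-hardness for box kernels and asks about the Gaussian kernel. Theorem \ref{T:alg} reduces the running time to $d\cdot k^{O(\log\log k+\log(1/\varepsilon))}$, which is quasi-polynomial even for $\varepsilon=k^{-O(1)}$.

\subsection{Organization}

Section \ref{S:prelim} describes modes as barycenters and records the form of merge tree stability that we need. Section \ref{S:many} proves the first bound in \eqref{E:results}, and Section \ref{S:fixed} proves the second. Section \ref{S:upper} bounds the number of prominent modes, and Section \ref{S:alg} gives the algorithm. Section \ref{S:end} lists what remains open.

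\section{Preliminaries}\label{S:prelim}

Throughout, $|\cdot|$ is the Euclidean norm, logarithms are natural, and $\KL$ denotes relative entropy. The facts about entropy that we use are the chain rules, convexity, data processing and Fano's inequality, all of which are in \cite{CT}.

\subsection{Modes as Barycenters}

\begin{definition}
The \emph{potential} of $\mu$ is $U_\mu\coloneqq-\log f_\mu\ge0$. For $x\in\R^d$, the \emph{local measure} at $x$ is the probability measure
\[
dp_x(a)\coloneqq\exp\big(U_\mu(x)-|x-a|^2/2\big)\,d\mu(a).
\]
\end{definition}

The potential is smooth, and its local minima are the modes. We write $U$ for $U_\mu$ when the measure is clear.

\begin{proposition}\label{P:bary}
Let $x$ be a critical point of $U$ and let $y\in\R^d$. Then:
\begin{enumerate}[\rm(i)]
\item $x$ is the barycenter of $p_x$;
\item $\KL(p_x\|\mu)\le U(x)$ and $\int|a-x|^2\,dp_x(a)\le2U(x)$;
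\item $\KL(p_x\|p_y)=U(x)-U(y)+|x-y|^2/2$, and in particular $U(y)\le U(x)+|x-y|^2/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Differentiating \eqref{E:f} gives $\nabla U(x)=x-\int a\,dp_x(a)$, which proves (i). By the definition of $p_x$,
\[
\KL(p_x\|\mu)+\frac12\int|a-x|^2\,dp_x(a)=U(x).
\]
Both terms on the left are nonnegative, which proves (ii). Finally,
\[
\KL(p_x\|p_y)=U(x)-U(y)+\frac12\int\big(|a-y|^2-|a-x|^2\big)\,dp_x(a),
\]
and the integral equals $|x-y|^2$ by (i).
\end{proof}

\subsection{Branches and Wells}

Two points $x,y$ merge in the merge tree of $U$ at the height $\inf_\gamma\max_\gamma U$, where $\gamma$ ranges over the paths from $x$ to $y$.

\begin{definition}
Let $\delta>0$. A set of modes is \emph{$\delta$-separated} if any two distinct members $x,y$ merge at height at least $\max\{U(x),U(y)\}+\delta$.
\end{definition}

Thus, the corresponding leaves lie on disjoint branches of length at least $\delta$. We detect such branches using the following notion.

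\begin{definition}
The \emph{depth} of a nonempty compact set $B\subset\R^d$ for a continuous function $U$ is $\min_{\partial B}U-\min_BU$. We call $B$ a \emph{well} if its depth is positive.
\end{definition}

The next lemma is a localized form of the stability of merge trees. Localization is needed because the potentials that we compare are close only on a small region.

\begin{lemma}[Stability of Wells]\label{L:wells}
\begin{enumerate}[\rm(i)]
\item If $|U-U'-c|\le\varepsilon$ on $B$ for some constant $c$, then the depths of $B$ for $U$ and for $U'$ differ by at most $2\varepsilon$.
\item If a potential $U$ has $N$ wells with disjoint interiors, each of depth at least $\delta$, then it has $N$ modes that are $\delta$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), each of the two minima changes by $c$, up to an error of at most $\varepsilon$. For (ii), choose a minimizer of $U$ in each well. It lies in the interior, so it is a mode. A path between two of the chosen points meets the boundaries of both wells, which gives the required merge height.
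\end{proof}

\begin{lemma}\label{L:morse}
Let $d\ge2$ and $k\ge3$. For almost every $(a_1,\dots,a_k)\in(\R^d)^k$, all critical points of the equally weighted mixture with these centers are nondegenerate.
\end{lemma}

\begin{proof}
The non-collinear $k$-tuples form an open set $\Omega$ of full measure. On $\Omega\times\R^d$, consider the map $\Phi(a,x)=\sum_i(a_i-x)e^{-|a_i-x|^2/2}$, which is $k$ times the gradient of the mixture. Its derivative with respect to $a_i$ is a positive multiple of the symmetric matrix $\mathrm{Id}-(a_i-x)(a_i-x)^{\mathsf T}$. Suppose that $v\ne0$ is orthogonal to the ranges of all these matrices. Then $v=\langle a_i-x,v\rangle(a_i-x)$ for every $i$, so the centers are collinear, a contradiction. Hence $\Phi$ is a submersion. By the parametric transversality theorem \cite[Chapter 2]{GP}, $0$ is a regular value of $\Phi(a,\cdot)$ for almost every $a$.
\end{proof}

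\begin{proposition}\label{P:count}
Let $d\ge2$, and let $\mu$ be the empirical measure of a list of $k_0\ge3$ points of $\R^d$, with repetitions allowed. Suppose that $U_\mu$ has $N$ wells with disjoint interiors, each of depth greater than $\delta>0$. Then, for every $k\ge k_0$, some equally weighted $k$-mixture on $\R^d$ has $N$ nondegenerate $\delta$-separated modes. If $k=k_0$, the potential at these modes can be made arbitrarily close to the minima of $U_\mu$ on the wells.
\end{proposition}

\begin{proof}
Append $k-k_0$ points to the list, far from the wells. On the union of the wells, this changes the potential by the constant $\log(k/k_0)$ plus an arbitrarily small error. Now move the $k$ points slightly, so that they are distinct and the conclusion of Lemma \ref{L:morse} holds. This causes another arbitrarily small error on the wells. The claim follows from Lemma \ref{L:wells}.
\end{proof}

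\section{Mixtures with Many Modes}\label{S:many}

In this section, $d\ge2$ is a power of two, and
\[
h\coloneqq\frac1{8d^2},\qquad\lambda\coloneqq\Big(\frac h{\tanh h}\Big)^{1/2}.
\]
Note that $1<\lambda^2<2$. We use the rescaled variable $u=\lambda x$. If $\xi$ is a random vector in $\{\pm1\}^d$ and $\mu$ is the law of $\lambda\xi$, then
\begin{equation}\label{E:potential}
U_\mu(x)=\frac{\lambda^2d}2+\frac{|u|^2}{2\lambda^2}-\log\E\,e^{\langle\xi,u\rangle}.
\end{equation}
For $s\in\{\pm1\}^d$, let $B_s\coloneqq\{x\colon0\le s_ju_j\le2h\text{ for all }j\}$. These $2^d$ boxes have disjoint interiors.

\subsection{The Full Cube}

Let $\nu$ be the uniform measure on $\{\pm\lambda\}^d$.

\begin{lemma}\label{L:cube}
Each $B_s$ has depth at least $h^4/16$ for $U_\nu$.
\end{lemma}

\begin{proof}
By \eqref{E:potential}, $U_\nu(x)=\lambda^2d/2+\sum_jv(u_j)$, where $v(r)=r^2/(2\lambda^2)-\log\cosh r$ is even. Put $g(r)=(\tanh r)/r$, so that $v'(r)=r\,(g(h)-g(r))$. For $0<r\le1/2$,
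\[
-g'(r)=\frac{\sinh r\cosh r-r}{r^2\cosh^2r}\ge\frac{2r}{3\cosh^2r}\ge\frac r2.
\]
Therefore, on $[0,2h]$, the derivative $v'(r)$ has the sign of $r-h$ and satisfies $|v'(r)|\ge r|r^2-h^2|/4$. Integrating from $h$, we obtain
\[
v(r)-v(h)\ge\frac{(r^2-h^2)^2}{16},\qquad0\le r\le2h.
\]
The minimum of $U_\nu$ on $B_s$ is thus attained at $u=hs$. At a boundary point, some $|u_j|$ equals $0$ or $2h$, and this coordinate contributes an excess of at least $h^4/16$.
\end{proof}

\subsection{Thinning the Cube}

We recall the sample space of \cite{ABI}, which comes from BCH codes, and include the short proof. Index the coordinates of $\R^d$ by the field $\F_d$, and let $\mathrm{Tr}\colon\F_d\to\F_2$ be the trace. For $(c,\alpha,\beta)$ uniform on $\F_2\times\F_d\times\F_d$, define
\begin{equation}\label{E:bch}
\xi_z\coloneqq(-1)^{c+\mathrm{Tr}(\alpha z+\beta z^3)},\qquad z\in\F_d.
\end{equation}

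\begin{lemma}[\cite{ABI}]\label{L:bch}
The vectors $\xi$ and $-\xi$ have the same law. The moments of $\xi$ of order at most four agree with those of the uniform distribution on $\{\pm1\}^d$.
\end{lemma}

\begin{proof}
Changing $c$ reverses the sign of $\xi$. Since $\xi_z^2=1$, it remains to show that $\E\prod_{z\in T}\xi_z=0$ whenever $1\le|T|\le4$. This expectation vanishes unless $|T|$ is even and $\sum_{z\in T}z=\sum_{z\in T}z^3=0$. For $|T|=2$, the first sum is nonzero. If $T=\{z_1,z_2,z_3,z_4\}$ satisfies both equations, then $z_1+z_2=z_3+z_4=w\ne0$. In characteristic two, $z_1^3+z_2^3=w^3+wz_1z_2$, and likewise for $z_3,z_4$. Hence $z_1z_2=z_3z_4$. The two pairs are then the roots of the same quadratic, which contradicts $|T|=4$.
\end{proof}

Let $\mu$ be the law of $\lambda\xi$, with $\xi$ as in \eqref{E:bch}. It is the empirical measure of a list of $2d^2$ points.

\begin{lemma}[The Thinning Lemma]\label{L:thin}
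On $\bigcup_sB_s$, we have $|U_\mu-U_\nu|\le h^4/200$.
\end{lemma}

\begin{proof}
Fix $u$ with $|u_j|\le2h$ for all $j$. Let $Y=\langle\xi,u\rangle$, where $\xi$ is either the vector \eqref{E:bch} or uniform on $\{\pm1\}^d$. In both cases $Y$ is symmetric, so
\[
\E\,e^Y=\E\cosh Y=1+\frac{\E Y^2}2+\frac{\E Y^4}{24}+\E\,\rho(Y),
\]
where $\rho(y)=\sum_{n\ge3}y^{2n}/(2n)!$. By Lemma \ref{L:bch}, the first three terms are the same in the two cases, and $\E Y^4\le3|u|^4\le48h^4d^2$. Moreover, $|Y|\le2hd\le1/4$, and $0\le\rho(y)\le y^6/700$ for $|y|\le1/4$. Using $h^2d^4=1/64$, we get
\[
0\le\E\,\rho(Y)\le\frac{(2hd)^2\cdot48h^4d^2}{700}=\frac{3h^4}{700}<\frac{h^4}{200}.
\]
The two values of $\E\,e^Y$ therefore differ by at most $h^4/200$. Both are at least $1$, so the same bound holds for their logarithms. Now apply \eqref{E:potential}.
\end{proof}

\begin{theorem}[Superpolynomially Many Modes]\label{T:main}
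Let $d\ge2$ be a power of two and let $k=2d^2$. There is an equally weighted $k$-mixture on $\R^d$ with $2^d$ nondegenerate modes. These modes are $\delta$-separated for $\delta=1/(5120k^4)$, and the potential at each of them is less than $d$. Moreover,
\[
M(k)\ge2^{\sqrt{k/8}}\qquad\text{for every integer }k\ge8.
\]
\end{theorem}

\begin{proof}
By Lemmas \ref{L:cube}, \ref{L:thin} and \ref{L:wells}(i), each $B_s$ has depth at least
\[
\frac{h^4}{16}-\frac{h^4}{100}>\frac{h^4}{20}=\frac1{5120k^4}
\]
for $U_\mu$, where we used $h=1/(4k)$. Since $0\in B_s$, the minimum of $U_\mu$ on $B_s$ is at most $\lambda^2d/2<d$. Proposition \ref{P:count} gives the first assertions. For arbitrary $k\ge8$, choose a power of two $d\ge2$ with $2d^2\le k<8d^2$, and apply the same proposition with $k_0=2d^2$.
\end{proof}

The branch lengths in Theorem \ref{T:main} tend to zero, although only polynomially fast. The next corollary shows that every polynomial growth rate is already reached with branches of a fixed length.

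\begin{corollary}
For every $A>0$, there is $\delta>0$ with the following property. For infinitely many $k$, some equally weighted $k$-mixture has at least $k^A$ nondegenerate $\delta$-separated modes.
\end{corollary}

\begin{proof}
Fix a power of two $d$ with $2^d\ge(2d^2)^A$. The potential of the $r$-fold product $\mu^{\otimes r}$ is the sum of the potentials of its factors. Hence each of the $2^{dr}$ products $B_{s_1}\times\dots\times B_{s_r}$ has depth greater than $h^4/20$. Apply Proposition \ref{P:count} with $k=(2d^2)^r$.
\end{proof}

\section{Modes in Fixed Dimension}\label{S:fixed}

In this section, we start with a continuous measure whose modes form an $m$-dimensional torus, although its support has dimension $t<m$. Discretizing the support with about $n^t$ points then breaks the torus into $n^m$ modes. Placing polygons in orthogonal planes is reminiscent of Lenz's construction for unit distances \cite{Erd}. Here each center has to lie in a product of more than half of the planes.

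Fix $t\ge3$, set $m=2t-2$, and identify $\R^{2m}$ with $\mathbb C^m$. Let $n\ge3$ and $\omega=e^{2\pi i/n}$, and let $\lambda>0$ be a radius to be chosen below. For each $t$-element set $T\subset\{1,\dots,m\}$, take all points whose coordinates in $T$ are $\lambda$ times powers of $\omega$ and whose other coordinates are zero. Let $\mu_n$ be the uniform measure on these $\binom mtn^t$ points. With $u=\lambda x$, its potential is
\begin{equation}\label{E:Un}
U_n(x)=\frac{\lambda^2t}2+\frac{|u|^2}{2\lambda^2}-\log\Big(\binom mt^{-1}\sum_{|T|=t}\prod_{j\in T}J_n(u_j)\Big),
\end{equation}
where
\begin{equation}\label{E:J}
J_n(z)\coloneqq\frac1n\sum_{l=0}^{n-1}e^{\mathrm{Re}(z\omega^{-l})}=\sum_{\substack{p,q\ge0\\p\equiv q\ (\mathrm{mod}\ n)}}\frac{z^p\bar z^q}{2^{p+q}\,p!\,q!}.
\end{equation}
As $n\to\infty$, $J_n(z)$ converges uniformly on compact sets to $J(|z|^2/4)$, where $J(s)=\sum_{p\ge0}s^p/(p!)^2$. Put $s_j=|u_j|^2/4$. Then $U_n$ converges uniformly on compact sets to
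\begin{equation}\label{E:Uinf}
U_\infty(x)=\frac{\lambda^2t}2+\frac2{\lambda^2}\sum_js_j-G(s),\qquad
G(s)\coloneqq\log\Big(\binom mt^{-1}\sum_{|T|=t}\prod_{j\in T}J(s_j)\Big).
\end{equation}

\begin{lemma}\label{L:torus}
There are $\lambda,\sigma>0$, depending only on $t$, such that
\[
R\coloneqq\{x\colon\sigma/2\le s_j\le2\sigma\text{ for all }j\}
\]
is a well for $U_\infty$.
\end{lemma}

\begin{proof}
The function $G$ is smooth near $0\in\R^m$ and does not depend on $\lambda$. Let $\kappa=(t-1)/(m-1)$ and $\one=(1,\dots,1)$. Since $J(0)=J'(0)=1$ and $J''(0)=1/2$, we have
\[
\nabla G(0)=\frac tm\one,\qquad
\nabla^2G(0)=\frac tm\Big[\Big(\frac12-\kappa\Big)\mathrm{Id}+\Big(\kappa-\frac tm\Big)\one\one^{\mathsf T}\Big].
\]
The choice $m=2t-2$ gives $\kappa>1/2$, and $t\le m$ gives $\kappa\le t/m$. Thus $\nabla^2G(0)$ is negative definite, and $G$ is strictly concave on $[0,2\sigma]^m$ for some $\sigma>0$. Since $G$ is symmetric and has positive partial derivatives there, $\nabla G(\sigma\one)=\gamma\one$ for some $\gamma>0$. Choose $\lambda^2=2/\gamma$. By \eqref{E:Uinf}, $U_\infty$ is then a strictly convex function of $s\in[0,2\sigma]^m$ with its unique minimum at $\sigma\one$. Every point of $\partial R$ has some $s_j\in\{\sigma/2,2\sigma\}$, so $R$ has positive depth.
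\end{proof}

\begin{theorem}[Superlinear Growth in Fixed Dimension]\label{T:fixed}
Let $t\ge3$ and $d\ge4t-4$. There is $c_t>0$ such that, for all sufficiently large $k$, some equally weighted $k$-mixture on $\R^d$ has at least $c_tk^{2-2/t}$ nondegenerate modes. In particular, $M(8,k)\ge c_3k^{4/3}$ for large $k$.
\end{theorem}

\begin{proof}
Fix $\lambda$, $\sigma$ and $R$ as in Lemma \ref{L:torus}. By Lemma \ref{L:wells}(i), $R$ is a well for $U_n$ when $n$ is large. Divide it into $n^m$ compact sectors with disjoint interiors,
\[
R_l\coloneqq\{x\in R\colon|\arg(x_j\omega^{-l_j})|\le\pi/n\text{ for all }j\},\qquad l\in\{0,\dots,n-1\}^m.
\]
The function $U_n$ is unchanged when any one coordinate is multiplied by $\omega$. Its minimum on each sector therefore equals $\min_RU_n$.

We claim that this minimum is not attained at any $x\in\partial R_l$. If $x\in\partial R$, this holds because $R$ is a well. Otherwise, $\arg(x_j\omega^{-l_j})=\pm\pi/n$ for some $j$. For $r>0$, \eqref{E:J} gives $J_n(re^{\pm\pi i/n})<J_n(r)$, because the terms with $(p-q)/n$ odd change sign. Since $J_n>0$, formula \eqref{E:Un} shows that replacing $x_j$ by $|x_j|\omega^{l_j}$ strictly decreases $U_n$. The new point is still in $R$, which proves the claim. Hence all $n^m$ sectors are wells.

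If $d>2m$, regard $\mu_n$ as a measure on $\R^{2m}\times\R^{d-2m}$. Its potential is $U_n(x)+|x'|^2/2$, so the products of the sectors with the closed unit ball are wells. Given a large $k$, let $n$ be the largest integer with $\binom mtn^t\le k$. Proposition \ref{P:count} yields an equally weighted $k$-mixture with at least $n^m\ge c_tk^{m/t}$ nondegenerate modes, and $m/t=2-2/t$.
\end{proof}

\section{Prominent Modes}\label{S:upper}

We now bound the number of long branches in the lower part of the merge tree. By Proposition \ref{P:bary}, a mode can be recovered by averaging samples from its local measure, as in Maurey's empirical method \cite{Pis}. The argument bounds the information that these samples carry, in the spirit of \cite{YB}. Each sample carries less than the previous ones, because local measures at nearby critical points are close in relative entropy.

\begin{theorem}[Dimension-Free Bound]\label{T:upper}
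Let $\mu$ be any Borel probability measure on $\R^d$, and let $H\ge1$ and $0<\delta\le1$. A $\delta$-separated set of modes at which $f_\mu\ge e^{-H}$ has at most $(20H/\delta)^{4H}$ elements.
\end{theorem}

\begin{proof}
It suffices to consider a finite such set $S$, of size $N\ge2$. Let $x,y\in S$ be distinct. By Proposition \ref{P:bary}(iii), applied at the nearer endpoint, the potential on the segment from $x$ to $y$ is at most $\max\{U(x),U(y)\}+|x-y|^2/8$. Hence $|x-y|^2\ge8\delta$.

Let $X$ be uniform on $S$. Given $X$, draw $A_1,A_2,\dots$ independently from $p_X$, and let $\bar A_i$ be the average of the first $i$ draws. Proposition \ref{P:bary}(i) and (ii) give
\begin{equation}\label{E:maurey}
\E|\bar A_i-X|^2\le\frac{2H}i,\qquad I(X;A_1)\le\E\,\KL(p_X\|\mu)\le H,
\end{equation}
where $I$ denotes mutual information.

Fix $i\ge1$, and let $X'$ be a conditionally independent copy of $X$ given $A_1,\dots,A_i$. The conditional law of $A_{i+1}$ given these draws is $\E[p_{X'}\mid A_1,\dots,A_i]$. By convexity of relative entropy and Proposition \ref{P:bary}(iii),
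\[
I(X;A_{i+1}\mid A_1,\dots,A_i)\le\E\,\KL(p_X\|p_{X'})=\frac12\E|X-X'|^2.
\]
The terms involving $U$ cancel because $X$ and $X'$ have the same law. The right side is the mean squared error of $\E[X\mid A_1,\dots,A_i]$, so it is at most $\E|\bar A_i-X|^2\le2H/i$. The chain rule now gives, for every $\ell\ge1$,
\begin{equation}\label{E:info}
I(X;A_1,\dots,A_\ell)\le H+2H(1+\log\ell).
\end{equation}

Take $\ell=\lceil2H/\delta\rceil\le3H/\delta$. By \eqref{E:maurey} and Markov's inequality, $|\bar A_\ell-X|^2<2\delta$ with probability at least $1/2$. On this event, $X$ is the point of $S$ nearest to $\bar A_\ell$. Fano's inequality therefore gives $\frac12\log N\le I(X;A_1,\dots,A_\ell)+\log2$. Together with \eqref{E:info}, this yields
\[
\log N\le2\log2+6H+4H\log(3H/\delta)\le4H\log(20H/\delta).\qedhere
\]
\end{proof}

\begin{corollary}\label{C:height}
Fix $C\ge1$, and let $d\ge2$. In any dimension, if $2^d$ modes are $d^{-C}$-separated, then at one of them the potential is at least $c\,d/\log d$, for all large $d$. Here $c>0$ depends only on $C$.
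\end{corollary}

\begin{proof}
Let $H$ be the maximum of $1$ and the largest potential at these modes. We may assume that $H\le d$. Theorem \ref{T:upper} gives $d\log2\le4H\log(20d^{C+1})$.
\end{proof}

The modes in Theorem \ref{T:main} have potential less than $d$, so they meet this bound up to the factor $\log d$.

\section{Finding the Highest Mode}\label{S:alg}

Let $f_\mu$ be a $k$-mixture with arbitrary weights, $k\ge2$, and let $0<\varepsilon\le1/2$. Put $\ell=\lceil2\varepsilon^{-1}\log k\rceil$. A \emph{trial} is the following randomized version of mean shift. Draw $A_1$ from $\mu$. For $1\le i<\ell$, draw $A_{i+1}$ from the local measure at the current average $\bar A_i$. Return $\bar A_\ell$. A trial takes $O(\ell kd)$ arithmetic operations and evaluations of the exponential function.

\begin{theorem}\label{T:alg}
A trial satisfies $f_\mu(\bar A_\ell)\ge(1-\varepsilon)\max f_\mu$ with probability at least $\frac14k^{-4-2\log\ell}$. Consequently, such a point can be found with probability at least $2/3$ using $d\cdot k^{O(\log\ell)}$ operations.
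\end{theorem}

\begin{proof}
Let $x$ be a global maximizer of $f_\mu$ and put $H=\log k$. Some center has weight at least $1/k$, so $U(x)\le H$. Let $Q$ be the law of $(A_1,\dots,A_\ell)$ in a trial, and let $P=p_x^{\otimes\ell}$. By Proposition \ref{P:bary}, $\E_P|\bar A_i-x|^2\le2H/i$. Since $x$ minimizes $U$, the same proposition gives $\KL(p_x\|p_y)\le|x-y|^2/2$ for every $y$. By the chain rule,
\[
\KL(P\|Q)=\KL(p_x\|\mu)+\sum_{i=1}^{\ell-1}\E_P\,\KL(p_x\|p_{\bar A_i})\le H(2+\log\ell).
\]
Let $E$ be the event that $|\bar A_\ell-x|^2\le2\varepsilon$. Markov's inequality gives $P(E)\ge1/2$, and data processing gives
\[
\KL(P\|Q)\ge P(E)\log\frac1{Q(E)}-\log2.
\]
Hence $Q(E)\ge\frac14k^{-4-2\log\ell}$. On $E$, Proposition \ref{P:bary}(iii) shows that $f_\mu(\bar A_\ell)\ge e^{-\varepsilon}f_\mu(x)\ge(1-\varepsilon)f_\mu(x)$. For the last assertion, run $\lceil8k^{4+2\log\ell}\rceil$ independent trials and keep the best output.
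\end{proof}

For rational input and $\varepsilon=k^{-O(1)}$, it suffices to compute the sampling probabilities and density values to polynomially many bits, and the running time is quasi-polynomial. At this accuracy, mode finding for the Gaussian kernel is therefore not NP-hard unless every problem in NP has a randomized quasi-polynomial time algorithm. This addresses the question of \cite{LMW} for inverse polynomial accuracy, but not for exponentially small $\varepsilon$.

\section{Summary and Concluding Remarks}\label{S:end}

We have shown that the number of modes of a mixture of $k$ isotropic Gaussians is not polynomially bounded in $k$, and that it is not linearly bounded in any fixed dimension $d\ge8$. Both constructions begin with a symmetric measure whose merge tree is easy to describe, and then replace it by a sparse measure under which the wells persist. Treating modes as barycenters of local measures limits how many prominent modes can lie above a given height, and it also leads to a faster search for the highest one.

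We have not determined the exact growth rate. Theorem \ref{T:main} and the upper bound of \cite{AEH} place $\log M(k)$ between constant multiples of $\sqrt k$ and $k^2$. Thinning the cube as in Section \ref{S:many} cannot improve the exponent $1/2$. Indeed, if the moments up to order four agree with those of the cube, then the $\binom d2$ functions $\xi_i\xi_j$ are orthonormal, so there are at least $\binom d2$ atoms. We also do not know whether $M(d,k)$ is linear in $k$ for $2\le d\le7$, or whether it is polynomial in $k$ for each fixed $d$.

\end{document}
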